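\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=violet]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notations}
\newtheorem*{idea}{Main ideas and organization of the paper}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathfrak L}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Ricci-flat ALE orbifolds without special geometry}
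\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study complete Ricci-flat ALE 4-orbifolds with isolated singularities. This is the class in which bubbles of non-collapsed Einstein 4-manifolds lie. We prove:
\begin{itemize}
\item The Bando-Kasue-Nakajima conjecture is false in this class. For all $p,q\geq1$ there are infinitely many simply connected spin examples with $b^+=p$, $b^-=q$ and holonomy $SO(4)$.
\item When $p,q\geq2$, the examples are not locally Hermitian for either orientation.
\item When $p=1$, they are Hermitian non-K\"ahler and linearly unstable.
\end{itemize}
The conjecture for smooth manifolds is not settled here.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By an \textit{ALE orbifold} $(M,h)$ we mean a complete, connected, oriented Riemannian 4-orbifold with finitely many singular points and with one end, asymptotic to a flat cone $\R^4/\Gamma$. The group at infinity $\Gamma$ and all the local groups are required to act freely on $S^3$. Ricci-flat ALE orbifolds are the blow-up limits of non-collapsed sequences of Einstein 4-manifolds with bounded energy \cite{anderson,bkn,bando}. In a tree of such bubbles, only the deepest ones are forced to be smooth. In this paper we construct Ricci-flat ALE orbifolds that carry no special geometry.

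Following Derdzi\'nski \cite{derdzinski} and Li \cite{li}, an oriented Ricci-flat 4-dimensional metric is said to be of
\begin{itemize}
\item \textit{Type I} if $W^+\equiv0$, in which case it is locally hyperk\"ahler;
\item \textit{Type II} if $W^+$ has exactly two distinct eigenvalues at each point, in which case it is locally Hermitian non-K\"ahler;
\item \textit{Type III} if $W^+$ has three distinct eigenvalues on a dense set, in which case it has no compatible local complex structure with the given orientation.
\end{itemize}
Type II gravitational instantons that collapse at infinity were classified in \cite{li}, building on \cite{bg}. Collapsed examples of Type III were found by Li-Sun \cite{ls}. The non-collapsed case is governed by the following conjecture.

\begin{conjecture}[Bando-Kasue-Nakajima \cite{bkn}]\label{conj:bkn}
A smooth, simply connected, Ricci-flat ALE 4-manifold is hyperk\"ahler for one of its orientations.
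\end{conjecture}

The hyperk\"ahler ones are classified by Kronheimer \cite{kronheimer}. Conjecture \ref{conj:bkn} is known in several cases:
\begin{itemize}
\item spin manifolds with $\Gamma\subset SU(2)$ and the standard spin structure at infinity \cite{nakajima};
\item resolutions of $\C^2/\Gamma$ \cite{lv};
\item Hermitian metrics, if $\Gamma\subset SU(2)$ \cite{liale} or if the metric is toric \cite{al};
\item toric metrics, if the manifold is spin \cite{lstoric} or if $\Gamma\subset SU(2)$ \cite{adnbkn}.
\end{itemize}
Li \cite{liale} singled out the existence of a Type III ALE metric as the essential difficulty. To our knowledge, every Ricci-flat ALE orbifold with isolated singularities found so far is of Type I for one orientation. For the role that the known examples play in the degeneration theory of Einstein metrics, see for instance \cite{lo}.

Our main result is that the picture changes completely once isolated singular points are allowed. We write $M^{\reg}$ for the regular part of $M$.

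\begin{theorem}\label{thm:main}
Let $p,q\geq1$ be integers. There are Ricci-flat ALE orbifolds $(M,h)$, with groups at infinity of arbitrarily large order, that have the following properties.
\begin{enumerate}
\item $M$ has at most $p+q+1$ singular points, all with cyclic local group. The manifold $M^{\reg}$ is simply connected and spin. For a suitable orientation, $b^+(M)=p$ and $b^-(M)=q$.
\item The holonomy group of $(M^{\reg},h)$ is $SO(4)$.
\item If $p,q\geq2$, then $h$ is of Type III for both orientations.
\end{enumerate}
\end{theorem}

So Conjecture \ref{conj:bkn} is false for orbifolds with isolated singularities, and Li's question has a positive answer in that class. The theorems of \cite{al} and \cite{lstoric} quoted above also fail there, since our examples are toric and spin, and some of them are Hermitian. Type I metrics are linearly stable, while the Hermitian examples are not.

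\begin{theorem}\label{thm:unstable}
When $p=1$, the orbifolds of Theorem \ref{thm:main} are Hermitian non-K\"ahler for one orientation. They are linearly unstable: the Lichnerowicz Laplacian is negative on some compactly supported trace-free symmetric 2-tensor.
\end{theorem}

The examples are explicit. Put $n=p+q+1$ and take parameters
$$(z,\mu)\in\mathcal P_n\coloneqq\{z_1<\dots<z_n,\ \ \mu_1,\dots,\mu_n>0\}.$$
For $m\in\C^n$ consider the Hankel determinants
\begin{equation}\label{eq:hankel}
H_k(m)\coloneqq\det\Big(\sum_bm_bz_b^{i+j}\Big)_{0\leq i,j<k}=\sum_{|S|=k}\Delta_S^2\prod_{b\in S}m_b,
\end{equation}
where $\Delta_S=\prod_{b<c\text{ in }S}(z_c-z_b)$. On the upper half-plane, with coordinate $w=z+i\rho$, set
$$r_b=|w-z_b|,\qquad u_b=\frac{w-z_b}{r_b},\qquad c_k=H_k(\mu u),\qquad N=H_p(\mu r)\,H_{p+1}(\mu/r).$$
Products and quotients of $n$-tuples are taken entry by entry. Our metrics are
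\begin{equation}\label{eq:metric}
h=N(d\rho^2+dz^2)+\frac{|\sigma|^2}{N},\qquad\sigma\coloneqq c_{p+1}\,d\phi_1-c_p\,d\phi_2 .
\end{equation}
For a general parameter, \eqref{eq:metric} has cone singularities along surfaces. Nevertheless the examples in Theorem \ref{thm:main} are far from sporadic.

\begin{theorem}\label{thm:dense}
For each $p,q\geq1$, there is a dense set of $(z,\mu)\in\mathcal P_{p+q+1}$ for which a torus quotient of \eqref{eq:metric} completes to an ALE orbifold with the properties (1)--(3) of Theorem \ref{thm:main}.
\end{theorem}

The simplest example we know has $p=q=1$, $z=(-2,0,1)$ and $\mu=(1,1,1)$. It has three singular points, with local groups $\Z_{25},\Z_9,\Z_{16}$, and $\Gamma=\Z_{42}$. See Example \ref{ex:42}.

We should be clear about what is not proved. We do not decide Conjecture \ref{conj:bkn} for smooth manifolds, and we do not know whether any of our orbifolds is a blow-up limit of smooth Einstein manifolds. What Theorem \ref{thm:main} says about the smooth conjecture is that it cannot follow from any argument that is insensitive to isolated quotient singularities.

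\begin{idea}
\
\begin{itemize}
\item The local metrics:

That toric Ricci-flat metrics can be written through Hankel determinants of a positive measure on the fixed points is due to Andersson-Dahl-Nilsson \cite{adngeroch}; see also \cite{adnbkn}. For $p=1$ this is the ansatz of Tod used in \cite{bg,al}. Toric ALE metrics with cone singularities also exist by harmonic map methods \cite{kl,ls}. We claim no novelty for the local metrics. Since we need exact normalizations, Sections \ref{sec:local} and \ref{sec:completion} contain a short independent verification of the Einstein equation and of the boundary behavior.

\item Removing the singular surfaces:

This is the new step. With a prescribed topology, asking all cone angles to be $2\pi$ is an overdetermined problem, because scaling is a symmetry of an ALE end. We instead let the metric choose the topology. The Killing fields that vanish on the axis, normalized to have cone angle $2\pi$, generate a lattice when the parameters are rational. The singularities are isolated exactly when each of these Killing fields is primitive in that lattice. In Section \ref{sec:arithmetic} we achieve this on a dense set of parameters, by combining the irreducibility of Hankel determinants with a congruence condition.

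\item Absence of special geometry:

The normalized Killing fields wind through a total angle larger than $p\pi$. A hyperk\"ahler or Hermitian structure would bound the winding. This is the relation between degree and type found by Li-Sun \cite{ls}, and in Section \ref{sec:special} we give a direct proof of the part we need. Theorem \ref{thm:unstable} is proved in Section \ref{sec:hermitian}, by adapting an idea of Biquard-Ozuch \cite{bo} to ALE ends.
\end{itemize}
\end{idea}

\begin{notation}
\
\begin{itemize}
\item The integers $p,q\geq1$ and $n=p+q+1$ are fixed throughout.
\item We write $\partial=\partial/\partial w$ and $\bar\partial=\partial/\partial\bar w$. A vector $v\in\R^2$ is identified with the Killing field $v^1\partial_{\phi_1}+v^2\partial_{\phi_2}$.
\item The function $\mathbf r$ is the distance to a base point. We write $T=O'(\mathbf r^\gamma)$ if $|\nabla^kT|=O(\mathbf r^{\gamma-k})$ for every $k\geq0$. An end is ALE of order $\gamma$ if $h$ differs from the flat metric by $O'(\mathbf r^{-\gamma})$.
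\end{itemize}
\end{notation}

\section{Preliminaries}

\subsection{Type II metrics}

We use the following local result \cite[Proposition 5]{derdzinski}; see also \cite[Section 2.1]{li}.

\begin{proposition}[Derdzi\'nski]\label{prop:derdzinski}
A connected oriented Ricci-flat 4-manifold is of Type I, II or III. In Type II, put $\lambda=2\sqrt6|W^+|_h>0$ and $g=\lambda^{2/3}h$. Then $g$ is locally K\"ahler, for a complex structure $J$ that is determined up to sign by the simple eigenvalue of $W^+$. Its scalar curvature is $s_g=\pm\lambda^{1/3}$, and $J\nabla_gs_g$ is a holomorphic Killing field.
\end{proposition}

The formula for the conformal change of scalar curvature gives, for either sign,
\begin{equation}\label{eq:superharmonic}
6\Delta_hs_g=-s_g^4<0 .
\end{equation}
On an orbifold we apply these facts to the regular part and to the uniformizing charts.

\subsection{Toric Ricci-flat metrics}

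Let $N>0$ and $\tau$ be functions on the upper half-plane, with $Y\coloneqq\Im\tau>0$. The metric
\begin{equation}\label{eq:weyl}
N(d\rho^2+dz^2)+\frac\rho Y\,|\tau\,d\phi_1-d\phi_2|^2
\end{equation}
is Ricci-flat if and only if
\begin{align}
\partial\bar\partial\tau+\frac{i}{4\rho}(\partial\tau-\bar\partial\tau)&=\frac{\partial\tau\,\bar\partial\tau}{iY},\label{eq:E1}\\
\bar\partial\log N&=-\frac i{4\rho}-\frac{i\rho}{Y^2}\,\bar\partial\tau\,\bar\partial\bar\tau.\label{eq:E2}
\end{align}
These are the usual reduced equations (see \cite[Section 2.1]{ls}) in complex notation. The first says that $\tau$ is an axisymmetric harmonic map into the hyperbolic plane.

\subsection{Orthogonal polynomials}

Let $\nu_1,\dots,\nu_n$ be positive weights, and write $\langle f\rangle=\sum_b\nu_bf(z_b)$. Let $G=(\langle x^{i+j}\rangle)_{0\leq i,j\leq p}$ and
$$K(x,y)=\sum_{i,j}(G^{-1})_{ij}\,x^iy^j .$$
This is the reproducing kernel: $\langle f\,K(\cdot,y)\rangle=f(y)$ whenever $\deg f\leq p$. Differentiating $\det G$ and $G^{-1}$ with respect to the weights gives
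\begin{equation}\label{eq:variation}
d\log H_{p+1}(\nu)=\sum_bK(z_b,z_b)\,d\nu_b,\qquad dK(x,y)=-\sum_bK(x,z_b)K(z_b,y)\,d\nu_b .
\end{equation}
Let $e(y)$ be the coefficient of $x^p$ in $K(x,y)$. It equals $H_p(\nu)/H_{p+1}(\nu)$ times the monic orthogonal polynomial of degree $p$, so it has real coefficients and real zeros. Heine's formula \cite[Section 2.2]{szego} reads
\begin{equation}\label{eq:heine}
H_p\big(((y-z_b)\nu_b)_b\big)=H_{p+1}(\nu)\,e(y).
\end{equation}

\section{The local metrics}\label{sec:local}

\begin{proposition}\label{prop:ricciflat}
For every $(z,\mu)\in\mathcal P_n$ we have
\begin{equation}\label{eq:wronskian}
\Im(c_{p+1}\bar c_p)=\rho N,
\end{equation}
and \eqref{eq:metric} is a Ricci-flat Riemannian metric over $\{\rho>0\}$.
\end{proposition}

\begin{proof}
We use the weights $\nu_b=\mu_b/r_b$, which depend on $w$. They satisfy
$$\mu_bu_b=(w-z_b)\nu_b,\qquad\mu_br_b=|w-z_b|^2\nu_b,\qquad\bar\partial\nu_b=-\frac{\nu_b}{2(\bar w-z_b)}.$$
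Put
$$k(x)=K(x,w),\quad\bar k(x)=K(x,\bar w),\quad\alpha=k(w),\quad\kappa=k(\bar w)>0,\quad A=e(w)\neq0 .$$
Note that $A$ is the leading coefficient of $k$.

\medskip\noindent\textbf{Step 1.} We prove \eqref{eq:wronskian}.

Give the complex polynomials of degree at most $p$ the Hermitian product $\langle f_1\bar f_2\rangle$. They split orthogonally into the line spanned by $\bar k$ and the multiples of $x-w$. Let $K'$ be the reproducing kernel in degree at most $p-1$ for the weights $\mu r$. The splitting gives, for real $x$,
\begin{equation}\label{eq:split}
K(x,x)=\frac{k(x)\bar k(x)}\kappa+|w-x|^2K'(x,x).
\end{equation}
The squared distance from the constant $1$ to the multiples of $x-w$ is $1/\kappa$. Computing the Gram determinant in the basis $1,(x-w),\dots,(x-w)x^{p-1}$, we get $H_{p+1}(\nu)=H_p(\mu r)/\kappa$. Together with \eqref{eq:heine}, this shows
$$N=\kappa H_{p+1}(\nu)^2,\qquad c_p=A\,H_{p+1}(\nu)\neq0 .$$

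Set $\tau=c_{p+1}/c_p$. The monic polynomial $P=k/A$ satisfies $\langle(w-x)Pf\rangle=0$ whenever $\deg f<p$. Using the basis $1,\dots,x^{p-1},P$ to compute $c_{p+1}$, we find $\tau=\sum_b\mu_bu_bP(z_b)^2$. The polynomial $\bar P-P$ and the derivatives of $P$ with respect to $w,\bar w$ have degree less than $p$. Hence
\begin{equation}\label{eq:tau}
\tau=\sum_b\mu_bu_b|P(z_b)|^2,\qquad d\tau=\sum_b\mu_bP(z_b)^2\,du_b .
\end{equation}
The first identity gives $Y=\Im\tau=\rho\kappa/|A|^2>0$. So $|c_p|^2Y=\rho N$, which is \eqref{eq:wronskian}. It follows that \eqref{eq:metric} has the form \eqref{eq:weyl}.

\medskip\noindent\textbf{Step 2.} We compute the derivatives.

Let $L=\big\langle k\,\frac{w-x}{\bar w-x}\big\rangle$. If $\deg f\leq p$, write $f=f(\bar w)+(\bar w-x)f_1$ with $\deg f_1<p$. Since $\langle(w-x)f_1k\rangle=0$, and since $\frac{w-x}{\bar w-x}=1+\frac{2i\rho}{\bar w-x}$, we obtain
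\begin{equation}\label{eq:key}
\Big\langle fk\,\frac{w-x}{\bar w-x}\Big\rangle=Lf(\bar w),\qquad\Big\langle\frac{fk}{\bar w-x}\Big\rangle=\frac{Lf(\bar w)-f(w)}{2i\rho}.
\end{equation}
We have $\partial u_b=\frac{u_b}{2(w-z_b)}$ and $\bar\partial u_b=-\frac{u_b}{2(\bar w-z_b)}$. So \eqref{eq:tau} and \eqref{eq:key} give
\begin{equation}\label{eq:dtau}
\partial\tau=\frac\alpha{2A^2},\qquad\bar\partial\tau=-\frac{\kappa L}{2A^2}.
\end{equation}
The quantities $\alpha$ and $A$ depend on $\bar w$ only through the weights. By \eqref{eq:variation} and \eqref{eq:key},
\begin{equation}\label{eq:dalpha}
\bar\partial\alpha=\frac12\Big\langle\frac{k^2}{\bar w-x}\Big\rangle=\frac{\kappa L-\alpha}{4i\rho},\qquad
\bar\partial A=\frac12\Big\langle\frac{ek}{\bar w-x}\Big\rangle=\frac{\bar AL-A}{4i\rho}.
\end{equation}

\medskip\noindent\textbf{Step 3.} We check the two equations.

From \eqref{eq:dtau} and \eqref{eq:dalpha},
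$$\bar\partial\partial\tau=\frac1{4i\rho}\Big(\frac{\alpha+\kappa L}{2A^2}-\frac{\alpha\bar AL}{A^3}\Big),\qquad
\frac i{4\rho}(\partial\tau-\bar\partial\tau)=-\frac1{4i\rho}\cdot\frac{\alpha+\kappa L}{2A^2}.$$
The sum is $-\alpha\bar AL/(4i\rho A^3)$. This equals $\partial\tau\bar\partial\tau/(iY)$, so \eqref{eq:E1} holds.

Next apply \eqref{eq:variation} to both factors of $N=H_p(\mu r)H_{p+1}(\nu)$. By \eqref{eq:split} and \eqref{eq:key},
$$\bar\partial\log N=\frac12\Big\langle\frac{|w-x|^2K'(x,x)-K(x,x)}{\bar w-x}\Big\rangle=-\frac1{2\kappa}\Big\langle\frac{\bar kk}{\bar w-x}\Big\rangle=\frac i{4\rho}\Big(\frac{\bar\alpha L}\kappa-1\Big).$$
By \eqref{eq:dtau}, $\bar\partial\tau\,\bar\partial\bar\tau/Y^2=-\bar\alpha L/(4\rho^2\kappa)$. So \eqref{eq:E2} holds.
\end{proof}

\section{Completion}\label{sec:completion}

The points $z_b$ cut the axis $\{\rho=0\}$ into the open intervals
$$I_0=(-\infty,z_1),\quad I_1=(z_1,z_2),\quad\dots,\quad I_n=(z_n,\infty),$$
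called \textit{rods}. On $I_a$ we have $u=\epsilon^a$, where $\epsilon^a_b=1$ for $b\leq a$ and $\epsilon^a_b=-1$ for $b>a$. So on $I_a$ the form $\sigma$ is real and constant, and it annihilates the \textit{rod vector}
\begin{equation}\label{eq:rodvectors}
v_a\coloneqq\big(H_p(\epsilon^a\mu),\,H_{p+1}(\epsilon^a\mu)\big)\in\R^2,\qquad0\leq a\leq n .
\end{equation}
In particular
\begin{equation}\label{eq:ends}
v_0=(-1)^p\big(H_p(\mu),-H_{p+1}(\mu)\big),\qquad v_n=\big(H_p(\mu),H_{p+1}(\mu)\big).
\end{equation}
Let $f_a>0$ be the value of $H_p(\mu r)$ at $w=z_a$. It does not depend on $\mu_a$.

\begin{definition}
A parameter $(z,\mu)$ is \textit{admissible} if the group $\LL=\Z v_0+\dots+\Z v_n$ is a lattice in $\R^2$ and every $v_a$ is a primitive element of $\LL$.
\end{definition}

For an admissible parameter, let $T^2=\R^2/2\pi\LL$. We define $M$ from $\{\rho\geq0\}\times T^2$ by collapsing the circle generated by $v_a$ over each point of $I_a$, and the whole torus over each $z_a$. Let $o_a\in M$ be the point over $z_a$.

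\begin{proposition}\label{prop:completion}
For every parameter and $1\leq a\leq n$,
\begin{equation}\label{eq:det}
\det(v_{a-1},v_a)=2\mu_af_a^2>0 .
\end{equation}
If the parameter is admissible, then \eqref{eq:metric} makes $M$ a Ricci-flat ALE orbifold, smooth away from $o_1,\dots,o_n$. The local group at $o_a$ and the group at infinity are the cyclic groups
$$\Gamma_a=\LL/(\Z v_{a-1}+\Z v_a),\qquad\Gamma=\LL/(\Z v_0+\Z v_n).$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} The rods.

Near a point of $I_a$, the functions $N>0$, $\Re c_k$ and $\rho^{-1}\Im c_k$ are smooth functions of $(\rho^2,z)$. By \eqref{eq:wronskian}, $v_a\neq0$. Write $\phi=\theta v_a+\psi v$, with $v$ independent of $v_a$. Using \eqref{eq:wronskian} again,
$$\Re\sigma=\rho^2F_1\,d\theta+F_2\,d\psi,\qquad\Im\sigma=\rho(N+\rho^2F_3)\,d\theta+\rho F_4\,d\psi,$$
where the $F_j$ are smooth in $(\rho^2,z)$ and $F_2\neq0$ on the axis. Therefore $h-N(d\rho^2+\rho^2d\theta^2+dz^2)$ is a quadratic expression in $\rho^2d\theta$ and $d\psi$, with coefficients smooth in $(\rho^2,z)$. So $h$ extends as a smooth Riemannian metric across the rod when $\theta$ has period $2\pi$. This is the case when $v_a$ is primitive in $\LL$. We also note that
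\begin{equation}\label{eq:surfacegravity}
h(v_a,v_a)=N\rho^2\,(1+O(\rho^2)).
\end{equation}

\medskip\noindent\textbf{Step 2.} The fixed points.

Near $z_a$ write $w-z_a=(\xi+i\eta)^2$ with $\xi,\eta\geq0$. Then
$$\rho=2\xi\eta,\qquad r_a=\xi^2+\eta^2,\qquad u_a=\frac{\xi+i\eta}{\xi-i\eta},$$
and $I_{a-1},I_a$ are given by $\xi=0$ and $\eta=0$ respectively. In this step, \textit{even} means a smooth function of $(\xi^2,\eta^2)$. By \eqref{eq:hankel}, $\widetilde N=r_aN$ is even, and $\widetilde N(0)=\mu_af_a^2$. Moreover $N(d\rho^2+dz^2)=4\widetilde N(d\xi^2+d\eta^2)$.

Each $c_k$ is an affine function of $u_a$. Let $c_k^\pm$ and $\sigma^\pm$ be obtained by replacing $u_a$ with $\pm1$. Then
$$(\xi-i\eta)c_k=\xi c_k^+-i\eta c_k^-.$$
At the origin, $(c_p^+,c_{p+1}^+)=v_a$ and $(c_p^-,c_{p+1}^-)=v_{a-1}$. Multiplying \eqref{eq:wronskian} by $r_a$ and comparing the quadratic terms in $(\xi,\eta)$ proves \eqref{eq:det}.

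We also get $(\xi-i\eta)\sigma=\xi\sigma_1-i\eta\sigma_2$, where the real forms
$$\sigma_1=\Re\sigma^++2\eta^2\rho^{-1}\Im\sigma^-,\qquad\sigma_2=\Re\sigma^--2\xi^2\rho^{-1}\Im\sigma^+$$
have even coefficients. Thus
$$h=4\widetilde N(d\xi^2+d\eta^2)+\widetilde N^{-1}(\xi^2\sigma_1^2+\eta^2\sigma_2^2).$$
Write $\phi=\theta_1v_{a-1}+\theta_2v_a$. We have $\sigma_1(v_a)=0$ on $\{\eta=0\}$ and $\sigma_2(v_{a-1})=0$ on $\{\xi=0\}$. So, with even coefficients $F_{ij}$,
$$\sigma_1=F_{11}\,d\theta_1+F_{12}\,\eta^2d\theta_2,\qquad\sigma_2=F_{21}\,\xi^2d\theta_1+F_{22}\,d\theta_2 .$$
By \eqref{eq:surfacegravity}, $F_{11}^2=4\widetilde N^2$ on $\{\xi=0\}$ and $F_{22}^2=4\widetilde N^2$ on $\{\eta=0\}$. It follows that
$$h-4\widetilde N(d\xi^2+\xi^2d\theta_1^2+d\eta^2+\eta^2d\theta_2^2)$$
is a quadratic expression in $\xi^2d\theta_1$ and $\eta^2d\theta_2$ with even coefficients. Hence $h$ is a smooth metric near $0\in\C^2$ in the coordinates $(\xi e^{i\theta_1},\eta e^{i\theta_2})$.

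A neighborhood of $o_a$ is the quotient of this chart by $\Gamma_a$. The class of $x_1v_{a-1}+x_2v_a\in\LL$ acts by $\mathrm{diag}(e^{2\pi ix_1},e^{2\pi ix_2})$. Since $v_{a-1}$ and $v_a$ are primitive, $x_1\in\Z$ if and only if $x_2\in\Z$. So $\Gamma_a$ is cyclic and acts freely on $S^3$.

\medskip\noindent\textbf{Step 3.} The end.

Now write $w=(\xi+i\eta)^2$ and $\phi=\theta_1v_0+\theta_2v_n$. The coordinates $(\xi e^{i\theta_1},\eta e^{i\theta_2})$ identify the end with the complement of a ball in $\C^2/\Gamma$, and as in Step 2 the group $\Gamma$ is cyclic and acts freely on $S^3$.

For small $t\geq0$, let $h_t$ be the metric \eqref{eq:metric} on the annulus $\{1\leq|w|\leq4\}$, with $z_b$ replaced by $tz_b$ in $r_b$ and $u_b$, but not in \eqref{eq:hankel}. For $t>0$, $h_t$ is $t$ times the pullback of $h$ under $w\mapsto w/t$. So \eqref{eq:wronskian} holds for $t>0$, and by continuity for $t=0$. The two rod vectors on the annulus are $v_0$ and $v_n$ for all small $t$. Step 1, with $t$ as a parameter, shows that $h_t$ is a smooth family of smooth metrics up to $t=0$.

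At $t=0$ we have $c_k=H_k(\mu)(w/|w|)^k$ and $N=H_p(\mu)H_{p+1}(\mu)/|w|$. With \eqref{eq:ends} this gives
$$h_0=4H_p(\mu)H_{p+1}(\mu)\,(d\xi^2+\xi^2d\theta_1^2+d\eta^2+\eta^2d\theta_2^2),$$
which is Euclidean. Since $h_t=h_0+O(t)$ in every $C^k$ norm, and $|w|$ is comparable to $\mathbf r^2$, the end is ALE of order 2. In particular $h$ is complete.
\end{proof}

\begin{example}\label{ex:42}
Take $p=q=1$, $z=(-2,0,1)$ and $\mu=(1,1,1)$. The rod vectors are
$$(-3,14),\quad(-1,-12),\quad(1,-6),\quad(3,14).$$
They generate $\LL=\Z\times2\Z$. In the basis $(1,0),(0,2)$ they become $(-3,7)$, $(-1,-6)$, $(1,-3)$, $(3,7)$, which are all primitive. The local groups have orders $25,9,16$, and $|\Gamma|=42$.

Rationality alone does not suffice. For $z=(-1,0,1)$ and the same $\mu$, the lattice is again $\Z\times2\Z$, but $v_0=(-3,6)$ is divisible by $3$. That metric is singular along the surface over $I_0$.
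\end{example}

\section{Admissible parameters}\label{sec:arithmetic}

\begin{lemma}\label{lem:irreducible}
For fixed distinct $z_1,\dots,z_n$ and $1\leq k\leq n-1$, the polynomial $H_k(m)$ is irreducible in $\C[m_1,\dots,m_n]$.
\end{lemma}

\begin{proof}
By \eqref{eq:hankel}, $H_k$ is homogeneous, has degree one in each variable, and contains every square-free monomial of degree $k$. Suppose that it is a product of two non-constant polynomials. The factors are homogeneous, and they involve complementary sets of variables $B_1$ and $B_2$. So $|S\cap B_1|$ is the same for all $k$-element sets $S$, and each such $S$ meets both $B_1$ and $B_2$. Fix one $S$. Since $k<n$, there is $b\notin S$, say with $b\in B_1$. Exchanging $b$ for an element of $S\cap B_2$ changes $|S\cap B_1|$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:admissible}
There is a dense set of admissible parameters in $\mathcal P_n$ for which some homomorphism $\chi:\LL\to\Z/2$ satisfies $\chi(v_a)=1$ for all $a$.
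\end{proposition}

\begin{proof}
Multiplying $z$ or $\mu$ by a positive constant changes all the $v_a$ by one diagonal matrix. So we may fix integers $z_1<\dots<z_n$, and it is enough to show that the rays spanned by suitable $\mu$ are dense. Write $v_a=(A_a(\mu),B_a(\mu))$, where $A_a$ and $B_a$ are polynomials with integer coefficients.

\medskip\noindent\textbf{Step 1.} We choose a line on which $A_a$ and $B_a$ have no common zero.

Since $1\leq p$ and $p+1\leq n-1$, Lemma \ref{lem:irreducible} shows that $A_a$ and $B_a$ are irreducible. Their degrees differ, so their common zero set $Z_a\subset\C^n$ has dimension at most $n-2$. Let $\mu^0=(1,\dots,1,0,\dots,0)$ have $p$ entries equal to one, and put $\Delta=\Delta_{\{1,\dots,p\}}$. By \eqref{eq:hankel},
\begin{equation}\label{eq:base}
A_a(\mu^0)=\pm\Delta^2\neq0\qquad\text{for every }a.
\end{equation}
In particular $\mu^0\notin Z_a$. If the complex line $\mu^0+\C m$ meets $Z_a$, then $m$ lies in the cone $\C\cdot(Z_a-\mu^0)$, whose closure has dimension at most $n-1$. So for a set of $m\in\Z_{>0}^n$ spanning a dense set of rays, the line misses every $Z_a$. Fix such an $m$, and put $\mu(t)=\mu^0+tm$.

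The polynomials $A_a(\mu(t)),B_a(\mu(t))\in\Z[t]$ are coprime over $\mathbb Q$. So some $\Z[t]$-linear combination of them is a positive integer $R_a$. For every integer $t$ we get
\begin{equation}\label{eq:gcd}
\gcd\big(A_a(\mu(t)),B_a(\mu(t))\big)\ \text{ divides }\ R\coloneqq2R_0R_1\cdots R_n .
\end{equation}

\medskip\noindent\textbf{Step 2.} We remove the primes that divide $R$.

Let $t$ be a positive multiple of $\Delta^2R$, and take $\mu=\mu(t)$. By \eqref{eq:base},
\begin{equation}\label{eq:congruence}
A_a(\mu)\in\Delta^2(\pm1+R\,\Z)\qquad\text{for every }a.
\end{equation}
Therefore $\LL\subset\Delta^2\Z\times\Z$, and $\LL$ is a lattice by \eqref{eq:det}. Suppose that $v_a=\ell v$ with $v\in\LL$ and $\ell$ prime. Then $\ell$ divides both coordinates of $v_a$, so $\ell$ divides $R$ by \eqref{eq:gcd}. But $\ell$ also divides $A_a(\mu)/\Delta^2$, which is prime to $R$ by \eqref{eq:congruence}. This contradiction shows that $(z,\mu)$ is admissible.

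Since $R$ is even, $\chi(v)=v^1/\Delta^2\bmod2$ has the required property. Finally, $\mu(t)/t\to m$ as $t\to\infty$, and density follows.
\end{proof}

\begin{remark}\label{rem:smooth}
The orbifold $M$ is smooth exactly when all the numbers \eqref{eq:det} equal the covolume of $\LL$. This imposes equations on the parameters, whereas Proposition \ref{prop:admissible} only needs coprimality. This is why our method does not reach Conjecture \ref{conj:bkn} itself.
\end{remark}

\section{Topology and absence of special geometry}\label{sec:special}

\subsection{Winding of the rod vectors}

By \eqref{eq:det}, the direction of $v_a$ is obtained from that of $v_{a-1}$ by a counterclockwise rotation through an angle in $(0,\pi)$. Let $\Theta$ be the sum of these $n$ angles. The sequence $(-1)^av_a$ then turns clockwise, through the total angle $n\pi-\Theta$.

\begin{lemma}\label{lem:winding}
We have $p\pi<\Theta<(p+1)\pi$, and hence $q\pi<n\pi-\Theta<(q+1)\pi$.
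\end{lemma}

\begin{proof}
By \eqref{eq:ends}, $\Theta\notin\pi\Z$. Since $\Theta$ is continuous in the parameters, we may assume that all the first coordinates $H_p(\epsilon^a\mu)$ are non-zero. They are the determinants of the quadratic forms $\sum_b\epsilon^a_b\mu_bf(z_b)^2$ on real polynomials $f$ of degree less than $p$. The form is negative definite for $a=0$ and positive definite for $a=n$, and each step adds a non-negative form of rank one. So the determinant changes sign exactly $p$ times. That is, the sequence $v_a$ crosses the vertical axis exactly $p$ times. With \eqref{eq:ends} this gives
$$\Theta=p\pi+2\arctan\frac{H_{p+1}(\mu)}{H_p(\mu)}.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:topology}
For an admissible parameter, $M^{\reg}$ is simply connected, and $b^+(M)=p$, $b^-(M)=q$ for a suitable orientation. If $\chi$ as in Proposition \ref{prop:admissible} exists, then $M^{\reg}$ is spin.
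\end{proposition}

\begin{proof}
The free part of $M$ has fundamental group $\LL$, and adding the surface over $I_a$ kills $v_a$. So $M\setminus\{o_1,\dots,o_n\}$ is simply connected, and then so is $M^{\reg}$.

On the free part, twist the spin structure of the $T^2$-invariant framing by $\chi$. The result extends over the surface above $I_a$ exactly when $\chi(v_a)=1$. It extends over those $o_a$ which are smooth points as well.

The spheres $S_1,\dots,S_{n-1}$ over the closures of the finite rods form a basis of $H_2(M;\mathbb Q)$. Let $d_a=\det(v_{a-1},v_a)$, computed in a positively oriented basis of $\LL$. For suitable orientations, the local computation for toric surfaces \cite{fulton} gives
$$S_a\cdot S_{a+1}=\frac1{d_{a+1}},\qquad S_a\cdot S_a=-\frac{\det(v_{a-1},v_{a+1})}{d_ad_{a+1}},$$
and the other intersection numbers vanish. Using $d_{a+1}v_{a-1}+d_av_{a+1}=\det(v_{a-1},v_{a+1})v_a$, one checks by induction that the leading minor of size $j$ is
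$$(-1)^j\frac{\det(v_0,v_{j+1})}{d_1\cdots d_{j+1}}.$$
In particular the form is non-degenerate. To compute its signature we may perturb the $v_a$ in $\R^2$ so that no minor vanishes. By Jacobi's rule, $b^+$ is the number of sign changes in $\det(v_0,v_1),\dots,\det(v_0,v_n)$. This is $\lfloor\Theta/\pi\rfloor=p$, and so $b^-=n-1-p=q$.
\end{proof}

\subsection{Excluding Type I and Type II}

\begin{proposition}\label{prop:types}
Fix an admissible parameter and either orientation of $M$. Then $h$ is not of Type I. If it is of Type II, then $\min(p,q)=1$.
\end{proposition}

\begin{proof}
We first consider any $T^2$-invariant K\"ahler orbifold structure $(g,J,\omega)$ on $M$. Since $M^{\reg}$ is simply connected, there is an invariant moment map $\mathbf x:M\to(\R^2)^*$. It descends to a local diffeomorphism on the open half-plane.

Choose $\tilde v_a=\pm v_a$ so that $\tilde v_a$ rotates the normal bundle of the surface over $I_a$ positively with respect to $J$. With the appropriate sign convention for $\mathbf x$, the function $\langle\mathbf x,\tilde v_a\rangle$ has a local minimum along that surface, including its end points. In the chart at $o_a$, the pair $(\langle\mathbf x,\tilde v_{a-1}\rangle,\langle\mathbf x,\tilde v_a\rangle)$ has leading terms $\mathrm{const}+(C_1\xi^2,C_2\eta^2)$ with $C_1,C_2>0$. So the sign of $\det(\tilde v_{a-1},\tilde v_a)$ is the sign of the Jacobian of $\mathbf x$, and does not depend on $a$. By \eqref{eq:det}, up to an overall sign, either $\tilde v_a=v_a$ for all $a$, or $\tilde v_a=(-1)^av_a$ for all $a$. By Lemma \ref{lem:winding},
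\begin{equation}\label{eq:turning}
\text{the sequence $\tilde v_a$ turns monotonically through an angle larger than $\min(p,q)\,\pi$.}
\end{equation}

Suppose that $h$ is of Type I. Then $\Lambda^+$ is flat, so $M^{\reg}$ has a three-dimensional space of parallel self-dual forms, and these extend to the orbifold charts. The torus acts on this space by rotations. So it preserves one of the K\"ahler structures, and it acts on the corresponding holomorphic volume form with some weight $\mathbf w\in(\R^2)^*$. At a point over $I_a$, the field $\tilde v_a$ acts on the complex tangent space with weights $(1,0)$. Hence $\langle\mathbf w,\tilde v_a\rangle=1$ for all $a$. All the $\tilde v_a$ lie in an open half-plane, which contradicts \eqref{eq:turning}.

Suppose that $h$ is of Type II. Since $M^{\reg}$ is simply connected, Proposition \ref{prop:derdzinski} gives a global $T^2$-invariant K\"ahler structure $(g,J)$. On the free part, $s_g$ is locally a function of $\mathbf x$, and its Hamiltonian vector field is $\sum_j(\partial s_g/\partial\mathbf x_j)\,\partial_{\phi_j}$. This field is holomorphic, and the $(1,0)$-parts of the $\partial_{\phi_j}$ form a holomorphic frame. So the real coefficients $\partial s_g/\partial\mathbf x_j$ are holomorphic, and hence constant. Thus
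$$s_g=\langle\mathbf x,\mathcal K\rangle+\mathrm{const}\qquad\text{for some }\mathcal K\in\R^2.$$
If $\min(p,q)\geq2$, then by \eqref{eq:turning} the closed cones spanned by consecutive pairs $\tilde v_{a-1},\tilde v_a$ cover $\R^2$. One of them contains $\mathcal K$, and then $s_g$ has a local minimum at the corresponding point $o_a$. This contradicts \eqref{eq:superharmonic}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:dense}]
Take a parameter from the dense set of Proposition \ref{prop:admissible}. By Propositions \ref{prop:completion} and \ref{prop:topology}, it defines a Ricci-flat ALE orbifold with property (1). Property (3) follows from Propositions \ref{prop:derdzinski} and \ref{prop:types}.

For (2), the holonomy group is connected because $M^{\reg}$ is simply connected. A proper connected subgroup of $SO(4)$ fixes a non-zero vector, a non-zero self-dual form, or a non-zero anti-self-dual form. For a Ricci-flat metric, the first case implies flatness and the other two imply $W^+\equiv0$ or $W^-\equiv0$. All of these are excluded by Proposition \ref{prop:types}. This proves Theorem \ref{thm:dense}.

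Finally, by \eqref{eq:ends} and \eqref{eq:det},
$$|\Gamma|\geq\frac{|\Gamma|}{|\Gamma_1|}=\frac{H_p(\mu)H_{p+1}(\mu)}{\mu_1f_1^2}.$$
Since $n-1\geq p+1$, the right side tends to infinity as $\mu_1\to0$ with the other parameters fixed. By density, $|\Gamma|$ is unbounded among our examples.
\end{proof}

\section{The Hermitian case}\label{sec:hermitian}

In this section $p=1$ and the parameter is admissible. We put
$$f=\sum_b\mu_br_b,\qquad f'=\sum_b\mu_bz_br_b .$$
By the coordinate descriptions in Section \ref{sec:completion}, $f$ is a smooth positive function on $M$. It is comparable to $\mathbf r^2$ on the end, and $f=O'(\mathbf r^2)$.

\begin{lemma}\label{lem:kahler}
For one orientation $h$ is of Type II, and $g=f^{-2}h$ is K\"ahler. The simple eigenvalue of $W^+$ is positive.
\end{lemma}

\begin{proof}
Let $m_j=\sum_b\mu_bu_bz_b^j$. Then $df=\Re(\bar m_0\,dw)$ and $df'=\Re(\bar m_1\,dw)$. From $r_b=u_b(\bar w-z_b)$ we get $f=\bar wm_0-m_1$ and $f'=\bar wm_1-m_2$. So
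$$c_1=m_0,\qquad c_2=m_0m_2-m_1^2=fm_1-f'm_0 .$$
Let $*$ be the Hodge star of the flat half-plane, and set
$$\gamma_1=\frac{\Im(\bar c_1dw)}\rho=\frac{*df}\rho,\qquad\gamma_2=\frac{\Im(\bar c_2dw)}\rho=\frac{f\,{*df'}-f'\,{*df}}\rho .$$
These forms are closed, because $d(\rho^{-1}{*dr_b})=0$. So there is an integrable complex structure $J$ on the free part with $(1,0)$-forms $\gamma_j+i\,d\phi_j$. By \eqref{eq:wronskian}, $c_2\gamma_1-c_1\gamma_2=N\,dw$. Hence $N\,dz+i\Re\sigma$ and $N\,d\rho+i\Im\sigma$ are $(1,0)$-forms, and $J$ is compatible with $h$. The fundamental form of $f^{-2}h$ is
$$f^{-2}\Re(d\bar w\wedge\sigma)=d(f'/f)\wedge d\phi_1+d(1/f)\wedge d\phi_2,$$
which is closed.

It follows that $W^+$ has a repeated eigenvalue everywhere. By Proposition \ref{prop:types}, $h$ is of Type II. So $J$ agrees up to sign with the complex structure of Proposition \ref{prop:derdzinski} and extends over $M$, and $f^{-2}$ is a constant multiple of $\lambda^{2/3}$. Since $s_g$ tends to zero at infinity, \eqref{eq:superharmonic} forces $s_g>0$. The simple eigenvalue of $W^+$ for a K\"ahler metric is $s_g/6$.
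\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
It remains to prove instability. The test tensor below is the one that Biquard-Ozuch \cite{bo} use in the compact and ALF settings. We use full tensor norms for $h$, and we identify 2-forms with skew endomorphisms. Let
$$Q(T)=\int_M|\nabla T|^2-2\langle\mathring RT,T\rangle$$
be the quadratic form of the Lichnerowicz Laplacian $\Delta_L$. Composition identifies $\Lambda^+\otimes\Lambda^-$ with the trace-free symmetric tensors, and there $\mathring R=W^+\otimes1+1\otimes W^-$.

Fix a small $\varepsilon>0$. We use two standard facts about ALE spaces, whose proofs are not affected by isolated quotient singularities.
\begin{itemize}
\item The $L^2$ harmonic 2-forms represent $H^2(M;\R)$ \cite{hhm}, and they are $O'(\mathbf r^{-4+\varepsilon})$.
\item For a 1-form $\beta=O'(\mathbf r^{-3+\varepsilon})$, there is $X=O'(\mathbf r^{-1+\varepsilon})$ with $\nabla^*\nabla X=\beta$.
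\end{itemize}
By Proposition \ref{prop:topology}, $b^-\geq1$ for either orientation. So there is a closed anti-self-dual form $\zeta\neq0$ with $\zeta=O'(\mathbf r^{-4+\varepsilon})$. Put
$$T=fJ\circ\zeta=O'(\mathbf r^{-2+\varepsilon}),\qquad\beta=\delta T .$$
With these decay rates, all boundary terms below vanish.

Because $f^{-2}h$ is K\"ahler, $|\nabla(fJ)|^2=12|df|^2$ and $|\delta(fJ)|=3|df|$. Because $\zeta$ is closed and anti-self-dual, $\beta$ equals $\zeta$ applied to $\delta(fJ)$, up to sign. So
$$|\beta|^2=\tfrac94|df|^2|\zeta|^2.$$
Let $a>0$ be the simple eigenvalue of $W^+$. Expand $|\nabla T|^2$, and use $\frac12\Delta|\zeta|^2=|\nabla\zeta|^2-2\langle W^-\zeta,\zeta\rangle$. The terms involving $\nabla\zeta$ and $W^-$ add up to the divergence of $\frac12f^2\nabla|\zeta|^2$. We are left with
\begin{equation}\label{eq:QT}
Q(T)=\int_M|\zeta|^2\big(3|df|^2-2af^2\big)=\frac43\|\beta\|^2-2\int_Maf^2|\zeta|^2,
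\end{equation}
where $\|\cdot\|$ is the $L^2$ norm.

Now solve $\nabla^*\nabla X=\beta$, and let $U$ be the trace-free part of $\delta^*X$. On a Ricci-flat space,
$$\Delta_L\delta^*X=\delta^*\beta,\qquad2\delta\delta^*X=\beta+d\delta X,$$
and $\beta=d\delta X+\delta dX$ is an orthogonal decomposition. Therefore
$$Q(T,U)=\|\beta\|^2,\qquad Q(U)=\tfrac12\|\beta\|^2+\tfrac14\|d\delta X\|^2\leq\tfrac34\|\beta\|^2 .$$
Combining this with \eqref{eq:QT},
$$Q\big(T-\tfrac43U\big)\leq Q(T)-\frac43\|\beta\|^2=-2\int_Maf^2|\zeta|^2<0 .$$
Since $T-\frac43U=O'(\mathbf r^{-2+\varepsilon})$, the inequality survives cutting off at a large radius.
\end{proof}

\end{document}
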